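# Infinitely many coexisting strange attractors in the Hénon family

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for almost every Jacobian $b\in(-1,1)$, some Hénon map with Jacobian $b$ has infinitely many pairwise disjoint strange attractors, each carrying an SRB measure. For every $k$, the Hénon maps with at least $k$ strange attractors include a set of positive Lebesgue measure. Both results follow from a theorem on two-parameter families of surface diffeomorphisms. Under a mild condition on eigenvalues, every curve of dissipative homoclinic tangencies is a $C^\infty$ limit of curves on which all but an arbitrarily small proportion of the maps have infinitely many strange attractors. The family itself is never perturbed.

## 1. Introduction

We write the Hénon family as
$$H_{a,b}(x,y)=(x^2-a-by,\;x),\qquad 0<|b|<1 .$$
For $a\ne0$ this map is linearly conjugate to $(1-ax^2+y,\,-bx)$.

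A *strange attractor* of a surface diffeomorphism $f$ is a compact invariant set $\Lambda$ with all of the following properties.

1. $\Lambda$ is the closure of the unstable manifold of a periodic saddle orbit.
2. The set of points whose forward orbits converge to $\Lambda$ has nonempty interior.
3. Some $z\in\Lambda$ has a dense forward orbit in $\Lambda$ and satisfies $\|Df^n(z)\|\ge e^{\kappa n}$ for some $\kappa>0$ and all $n\geq 0$.
4. $\Lambda$ is the support of an ergodic hyperbolic SRB measure.

### 1.1. Previous results

Benedicks and Carleson [BC] found strange attractors for a positive measure set of Hénon maps, and Benedicks and Young [BY] constructed their SRB measures. Mora and Viana [MV] and Berger [Be] treated general perturbations of the quadratic family. Newhouse [Ne] and Robinson [Ro] showed that unfolding a dissipative homoclinic tangency produces infinitely many sinks. Their argument uses the persistence of sinks under perturbation, which Hénon-like attractors lack.

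Colli [Co] obtained infinitely many strange attractors by successive perturbations in the space of all $C^\infty$ diffeomorphisms, or of all $C^\infty$ families. That method does not apply to a prescribed family. Barrientos and Rojas [BR] proved that the phenomenon is typical in certain open sets of families in dimension at least three. Mints and Turaev [MT] obtain infinitely many sinks on an open set of parameters, again after perturbing the family.

For prescribed families, the best results I know are the following.

- Benedicks and Palmisano [BP]: **two** strange attractors coexist for a positive measure set of Hénon maps with small $b$.
- Benedicks, Martens and Palmisano [BMP]: **one** strange attractor coexists with infinitely many sinks in a three-parameter extension of the Hénon family. With three parameters they also obtain curves of maps with infinitely many sinks.
- Palmisano [Pm]: three period-doubling Cantor attractors coexist in suitable three-parameter unfoldings, as do two of them and one strange attractor.

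### 1.2. New results

Suppose that a stable arc and an unstable arc depend on a parameter $p$ and have a quadratic tangency. In suitable coordinates they are $\{x=0\}$ and $\{x=\varphi(y,p)\}$. The critical value $m(p)$ of $\varphi(\cdot,p)$ is the *splitting function*. Its zeros, its sign changes and the simplicity of its zeros do not depend on the coordinates.

Let $\mathcal T_b$ be the set of $a$ for which $H_{a,b}$ has periodic saddles $P_1,P_2$, possibly equal, such that:

- for all $i,j$, $W^u(P_i)$ meets $W^s(P_j)$ transversally at a nonperiodic point;
- $W^u(P_1)$ and $W^s(P_2)$ have a quadratic tangency whose splitting function, with $b$ fixed, changes sign at $a$.

The tangencies that are dense in the Newhouse intervals of [Ne, Ro] are of this kind.

**Theorem A.**

1. *For every $b$ with $0<|b|<1$, the set $\mathcal T_b$ is nonempty. It contains the boundary point of the horseshoe locus.*
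2. *For Lebesgue almost every $b\in(-1,1)$, every open interval $V$ meeting $\mathcal T_b$ contains:*
   - *a parameter $a$ for which $H_{a,b}$ has infinitely many pairwise disjoint strange attractors and infinitely many sinks;*
   - *for each $k$, a positive measure set of parameters with at least $k$ pairwise disjoint strange attractors.*
3. *If $0<|b|<1$ and $a\in\mathcal T_b$, every neighbourhood of $(a,b)$ contains a $C^\infty$ arc on which a set of positive length consists of maps with infinitely many disjoint strange attractors. For each $k$, it also contains a set of positive area of maps with at least $k$ of them.*

Now let $f_p$, $p=(t,s)$, be a $C^\infty$ family of diffeomorphisms of a surface $M$. A *tangency curve* is a $C^\infty$ graph $s=\gamma(t)$ over a compact interval $I$, along which a periodic saddle $P$ has a continuously varying quadratic tangency between $W^u(P)$ and $W^s(P)$ with $\partial_sm\neq0$. We denote the eigenvalues of $P$ by $\lambda,\mu$, where $|\lambda|<1<|\mu|$, and put
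$$\theta=-\log|\lambda|/\log|\mu| .$$

**Theorem B.** *Let $\gamma$ be a tangency curve along which $|\lambda\mu|<1$. Assume that along $\gamma$*
$$\theta\notin\mathbb Q\quad\text{and}\quad \tfrac{d}{dt}(\lambda\mu)\ne0\qquad\text{for almost every }t\in I.\tag{H}$$
*Then for all $r\ge2$ and $\varepsilon>0$ there is $\tilde\gamma\in C^\infty(I)$ with $\|\tilde\gamma-\gamma\|_{C^r}<\varepsilon$ and the following properties.*

1. *For all $t$ in a set of measure greater than $|I|-\varepsilon$, the map $f_{t,\tilde\gamma(t)}$ has infinitely many pairwise disjoint strange attractors and infinitely many sinks.*
2. *For each $k$ there are $\sigma_k>0$ and a measurable set $G_k\subset I\times(-\sigma_k,\sigma_k)$ such that $f_{t,\tilde\gamma(t)+\sigma}$ has at least $k$ pairwise disjoint strange attractors for $(t,\sigma)\in G_k$. Every slice $\sigma=\mathrm{const}$ of $G_k$ has measure greater than $|I|-\varepsilon$.*

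Condition (H) holds if $\theta$ and $\lambda\mu$ have nonzero derivatives along $\gamma$. In an analytic family it suffices that both are nonconstant.

We make no claim about the area of the set of parameters with infinitely many attractors. Our curves are specially constructed, so the results are compatible with Palis' conjecture on finitude of attractors in typical families [Pa].

### 1.3. The idea

Beside a tangency curve lie strips of width about $\mu^{-2n}$ in which a return map is close to $X\mapsto X^2+c$. Inside these strips we find new tangency curves along which $c$ sweeps a prescribed interval while $t$ moves a distance of order $1/n$.

These pieces are exponentially close to the old curve but only polynomially short. They can therefore be glued together by a $C^r$-small change of the curve. By Vitali's theorem they can cover nearly all of $I$. Each piece is again a tangency curve, so the construction can be repeated.

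The limit curve crosses strips of every generation. We select strange attractor parameters only at the end, on this limit curve, so we never need a strange attractor to survive a perturbation.

The renormalization is that of Palis and Takens [PT]. Secondary tangency curves inside the strips were used in [BMP] to produce sinks. Sweeping the renormalized parameter along a persistent tangency appears in [BR], where it is achieved by perturbing the family. Uniform measure estimates for Hénon-like families were already used in [Co].

## 2. Results that we quote

Put $F^0_c(X,Y)=(X^2+c,0)$.

**(Q1) Berger's theorem** [Be, Main Theorem]. For every $\eta>0$ there are $c_0>-2$, close to $-2$, and $\delta_0>0$ with the following property. Let $\Psi(X,Y,c)$ have $C^2$ norm less than $\delta_0$. Then $F^0_c+\Psi(\cdot,\cdot,c)$ has an ergodic, hyperbolic, physical SRB measure for all $c$ in a subset of $[-2,c_0]$ of relative measure greater than $1-\eta$.

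**(Q2) Linearization** [Ta, IY]. If $\theta(p_0)$ is irrational, then for every finite $k$ the saddle has linearizing charts, for $p$ near $p_0$, that are jointly $C^k$ in the point and the parameter.

**(Q3) Invariant manifolds** [HPS, PT]. Local stable and unstable manifolds of a hyperbolic fixed point are as smooth as the family, jointly with the parameters, and are analytic for analytic families. They converge in $C^{k}$ when the families converge in $C^{k+1}$, even if the limit has stable eigenvalue $0$.

We also use the inclination lemma with parameters. If a smooth family of arcs crosses $W^u(O)$ transversally, then suitable subarcs of its backward iterates converge to any given compact arc of $W^s(O)$. The convergence is in every $C^k$, jointly with the parameters, on compact parameter sets.

**(Q4) Pesin theory** [Ka, LY]; see also [BCS, §2]. Let $\nu$ be a compactly supported ergodic hyperbolic SRB measure of a $C^2$ surface diffeomorphism. Then $W^u(x)\subset\operatorname{supp}\nu$ for $\nu$-almost every $x$. There is a saddle orbit $\mathcal O$, whose points have transverse homoclinic points, such that for almost every $x$ both $W^u(x)\cap W^s(\mathcal O)$ and $W^s(x)\cap W^u(\mathcal O)$ contain transverse intersections. An ergodic measure with one positive and one negative exponent is SRB exactly when its entropy equals the positive exponent.

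Three results specific to Hénon maps are quoted in §8. They are used only for Theorem A(1).

## 3. Windows

Let $Q=[-4,4]^2$ and $\hat Q=[-20,20]^2$. Let $C\subset[-2,0]$ be a nondegenerate compact interval and let $\delta>0$.

A *$(C,\delta)$-window* of a graph $s=\gamma(t)$ is a compact interval $J$ together with

- a $C^2$ diffeomorphism $c:J\to C$ with $\max|c'|<7\min|c'|$,
- an integer $R\geq 1$ and a $C^2$ family of embeddings $\Phi_t:\hat Q\to M$, $t\in J$,

such that
$$F_{c(t)}=\Phi_t^{-1}\circ f^R_{t,\gamma(t)}\circ\Phi_t$$
maps $Q$ into the interior of $\hat Q$ and $\|F-F^0\|_{C^2(Q\times C)}<\delta$.

The sets $f^i_{t,\gamma(t)}(\Phi_t(Q))$, $0\le i<R$, are the *floors* of the window. Their union is denoted $Z_t$. A window remains a window, with the same data, after a $C^2$-small change of $\gamma$.

**Lemma 1.** *For every $\eta>0$ there is a pair $(C,\delta)$ such that every $(C,\delta)$-window has the following properties.*

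(a) *The set of $t\in J$ for which $F_{c(t)}$ has an ergodic hyperbolic SRB measure $\nu$ supported in $[-3,3]^2$ has measure greater than $(1-\eta)|J|$.*

(b) *For each such $t$ and $\nu$, the set $\Lambda=\bigcup_{0\le i<R}f^i(\Phi_t(\operatorname{supp}\nu))$ is a strange attractor of $f=f_{t,\gamma(t)}$.*

*Proof.* (a) Apply (Q1) with $\eta/7$ and put $C=[-2,c_0]$. The function $F-F^0$ extends from $Q\times C$ to a function $\Psi$ on $\mathbb R^3$ whose $C^2$ norm is at most $K\delta$, where $K$ depends only on $C$. Take $K\delta<\min(\delta_0,1/2)$.

For the extended map, points with $|X|\ge3$ escape to infinity, and all images have $|Y|\le1/2$. Every invariant probability is therefore supported in $[-3,3]^2$, where the extension equals $F$. The distortion bound on $c(t)$ now gives (a).

(b) Decrease $\delta$ so that $|\det DF|<1/2$ on $Q$. Identify $F$ with $f^R$ through $\Phi_t$, put $\Lambda_0=\operatorname{supp}\nu$, and take $\mathcal O$ from (Q4).

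Let $x$ be $\nu$-typical. The curve $W^u(x)\subset\Lambda_0$ crosses $W^s(\mathcal O)$, so the inclination lemma gives $W^u(\mathcal O)\subset\Lambda_0$. Since $W^s(x)$ meets $W^u(\mathcal O)$, we also have $\Lambda_0=\omega(x)\subset\overline{W^u(\mathcal O)}$. This proves property 1 of a strange attractor.

For property 2 we use the classical area argument (compare [BC, PT]). Join a point of $\mathcal O$ to one of its homoclinic points by an unstable arc and by a short local stable arc. Their union contains a Jordan curve, which bounds a disc $D$. The curves $F^n(\partial D)$ stay in $Q$ and approach $\Lambda_0$ uniformly. Since $F$ embeds $Q$, induction shows that $F^n(D)$ is the disc bounded by $F^n(\partial D)$ and lies in $Q$. Its area tends to zero, so the distance from any of its points to its boundary tends to zero. Thus all of $D$ is attracted to $\Lambda_0$.

Averaging $\nu$ over $R$ iterates of $f$ gives property 4. For property 3, take a typical point $x$ and a number $\kappa>0$ smaller than its positive exponent. Let $n_0\geq0$ minimize $\log\|Df^n|E^u(x)\|-\kappa n$, and put $z=f^{n_0}(x)$. ∎

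For $C=[-1/2,0]$ and small $\delta$, every map in a $(C,\delta)$-window has a sink that visits every floor. Indeed, $X^2+c$ then has a fixed point with multiplier in $[1-\sqrt3,0]$.

## 4. Renormalization strips

In this section $\gamma$ is a tangency curve with $|\lambda\mu|<1$, and $t_0$ is an interior point of $I$ at which $\theta$ is irrational. Replacing $s$ by $s-\gamma(t)$, we assume $\gamma=0$ and put $p_0=(t_0,0)$. Replacing $f$ by an iterate, we assume that $P$ is fixed and $0<\lambda<1<\mu$. A window for an iterate of $f$ is also a window for $f$.

Fix $r\ge2$. We call a sequence of functions *negligible* if its $C^{r+2}$ norms, in all variables including parameters, decay exponentially in $n$. We use repeatedly that differentiating an $n$-th power a bounded number of times costs only a power of $n$.

By (Q2), take $C^{r+10}$ charts in which $f_p(x,y)=(\mu x,\lambda y)$ whenever both points lie in $[-2,2]^2$. After rescaling the axes, the tangency orbit contains $(1,0)$ and $f^N_{p_0}(1,0)=(0,1)$.

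Rescale once more, depending on $p$, so that the first coordinate of $f_p^N(x,0)$ has its critical point at $x=1$ and the second coordinate equals $1$ there. Then
$$f_p^N(1+\xi,y)=\big(m+\xi^2A(\xi)+yB(\xi,y),\;1+\xi G_1(\xi,y)+yG_2(\xi,y)\big).$$
All coefficients depend on $p$. The number $\alpha=A(0)$ is nonzero because the tangency is quadratic. The number $\beta=B(0,0)$ is nonzero because $f^N$ is a diffeomorphism. Also $m=s\,m_1(t,s)$ with $m_1\ne0$.

Choose a constant $\omega<1$ that exceeds the supremum of $\lambda\mu$ on a neighbourhood of $p_0$. Define
$$\Phi_{n,p}(X,Y)=\Big(1+\frac{X}{\alpha\mu^n},\;\lambda^n+\omega^n\mu^{-2n}Y\Big),\qquad c_n(p)=\alpha\mu^{2n}\big(m+\lambda^nB(0,\lambda^n)\big)-\alpha\mu^n .$$
Let $(1+\xi,y)$ be near $(1,0)$ and put $X=\alpha\mu^n\xi$. Its image under $f_p^{N+n}$ has $\Phi_{n,p}$-coordinates
$$X'=c_n(p)+X^2\frac{A(\xi)}{\alpha}+\alpha\mu^{2n}\big(yB(\xi,y)-\lambda^nB(0,\lambda^n)\big),\tag{1}$$
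$$Y'=\omega^{-n}\mu^{2n}\lambda^n(\xi G_1+yG_2).\tag{2}$$
These formulas are valid whenever they give $|X'|\le|\alpha|\mu^n$, because the last $n$ iterates then stay in the chart.

**Lemma 2.** *There is a compact interval $I_0$ around $t_0$ such that the following holds for large $n$.*

(a) *The equation $c_n(t,s)=c$ has a negligible solution $s=S_n(t,c)$ on $\Pi=I_0\times[-3,\frac18]$, and $\partial_cS_n\ne0$.*

(b) *For $p=(t,S_n(t,c))$, let $F_n=\Phi_{n,p}^{-1}\circ f_p^{N+n}\circ\Phi_{n,p}$. Then $F_n-F^0$ is negligible on $Q\times\Pi$.*

(c) *The functions $\log|\det DF_n|-n\log(\lambda\mu)(t,0)$ are bounded in $C^1(Q\times\Pi)$.*

*Proof.* (a) The equation reads
$$s=m_1^{-1}\big(\mu^{-n}-\lambda^nB(0,\lambda^n)+c\,\alpha^{-1}\mu^{-2n}\big).$$
The right side is negligible in $(t,s,c)$ and has nonzero $c$-derivative. The contraction principle and the implicit function theorem give (a).

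(b) On $Q$ both $\xi$ and $y$ are negligible, and hence so is $X^2(A(\xi)/\alpha-1)$. Hadamard's lemma gives
$$yB(\xi,y)-\lambda^nB(0,\lambda^n)=(y-\lambda^n)B_1+\lambda^n\xi B_2,$$
with $B_1,B_2$ bounded in $C^{r+2}$. The last term of (1) is thus $\alpha\omega^nYB_1+(\lambda\mu)^nXB_2$, which is negligible. So is
$$Y'=(\lambda\mu/\omega)^n\,XG_1/\alpha+\big(\omega^{-n}(\lambda\mu)^{2n}+\lambda^nY\big)G_2 .$$
Substituting $s=S_n(t,c)$ preserves these bounds.

(c) This follows from (a) and the identity $\det DF_n=(\lambda\mu)^n\det Df_p^N(1+\xi,y)$. ∎

We use $(t,c)$ as coordinates on the $n$-th strip. At fixed $t$, a zero of a splitting function is simple in $c$ exactly when it is simple in $s$. Although our charts have finite smoothness, the tangency curves found below are $C^\infty$, because the invariant manifolds are $C^\infty$.

## 5. Passing to a better saddle

Call a tangency curve *good* if its saddle satisfies the following along the whole curve.

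- **(G1)** $|\lambda|\mu^2<1$.
- **(G2)** Each of the four branches of $W^u(P)\setminus\{P\}$ and $W^s(P)\setminus\{P\}$ contains a transverse homoclinic point.
- **(G3)** $d\theta/dt\ne0$.

These conditions are unchanged when $f$ is replaced by an iterate.

**Lemma 3.** *In the setting of §4, suppose that $\frac{d}{dt}(\lambda\mu)\ne0$ at $t_0$. Then, over some interval $I_0$ around $t_0$, there are good curves $\gamma_n$ converging to $\gamma$ in $C^r(I_0)$.*

*Proof.* We first study $q_c(X)=X^2+c$. Its orbit of period two is
$$\zeta_\pm(c)=\tfrac12\big(-1\pm\sqrt{-3-4c}\big),$$
with multiplier $4(c+1)$. The function $c^2+c+\zeta_-(c)$ is positive at $-2$, negative at $-7/4$, and has negative derivative between these points. Let $c_*$ be its zero in this interval. Then
$$q_c^3(0)-\zeta_+=(c^2+c+\zeta_-)(c^2+c-\zeta_-)$$
has a simple zero at $c_*$.

Fix $c=c_*$ and let $U=(c,c^2+c)$. Since $\sqrt{-c}<3/2<-\zeta_-=c^2+c$, the inverse branch
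$$\psi(X)=\sqrt{-c-\sqrt{X-c}}$$
of $q_c^2$ maps $U$ into itself. It fixes $\zeta_+$ and extends to a holomorphic self-map of $\mathbb C\setminus(\mathbb R\setminus U)$ that is not onto. By the Schwarz lemma, $\psi^k\to\zeta_+$ on $U$.

Fix $k$ so large that $X_1=\psi^k(-\zeta_+)$ and $X_2=\psi^k(\sqrt{-c})$ lie in a small local unstable interval of $\zeta_+$. Then:

- $X_1\ne\zeta_+$, and $q_c^{2k+2}-\zeta_+$ has a simple zero at $X_1$;
- $q_c^{2k+4}-\zeta_+$ has a nondegenerate critical point at $X_2$, whose critical value for $c$ near $c_*$ is $q_c^3(0)-\zeta_+(c)$.

The point $(\zeta_+,0)$ is a hyperbolic fixed point of $(F^0_c)^2$. Its local unstable manifold is horizontal and its local stable manifold is vertical. Let $P_n(t,c)$ be its continuation for $F_n^2$.

Parametrize $W^u_{\rm loc}(P_n)$ by $X$, apply $F_n^l$, and take the signed horizontal distance to $W^s_{\rm loc}(P_n)$. Do this near $X_1$ with $l=2k+2$, and near $X_2$ with $l=2k+4$. By Lemma 2 and (Q3), the resulting functions of $(X,t,c)$ converge in $C^{r+1}$ to $q_c^l(X)-\zeta_+(c)$.

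Consequently $P_n$ has a transverse homoclinic point for $c$ near $c_*$. It also has a quadratic homoclinic tangency, with a simple zero of the splitting function, along a graph $c=c^{(n)}(t)$. Here $c^{(n)}\to c_*$ in $C^r(I_0)$. The tangency curves $\gamma_n(t)=S_n(t,c^{(n)}(t))$ therefore tend to $0$ in $C^r$.

Let $\lambda_n,\mu_n$ be the eigenvalues of $DF_n^2(P_n)$ along $\gamma_n$. Then $\mu_n\to4(c_*+1)<-3$ in $C^1$. Since $\det DF_n$ has constant sign, $\lambda_n\mu_n>0$. By Lemma 2(c),
$$\log(\lambda_n\mu_n)=2n\log(\lambda\mu)(t,0)+O(1)\quad\text{in }C^1 .$$
This gives (G1). Both eigenvalues are negative, so the orbit of a transverse homoclinic point visits all four branches, which gives (G2).

Finally, $\theta_n=1-\log(\lambda_n\mu_n)/\log|\mu_n|$ satisfies
$$\frac{\theta_n}{n}\longrightarrow-\frac{2\log(\lambda\mu)(t,0)}{\log|4(c_*+1)|}\quad\text{in }C^1 .$$
The limit has nonzero derivative if $I_0$ is small. This gives (G3). ∎

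## 6. The main step

**Proposition 4.** *Let $\gamma$ be a good curve over $I$, with saddle $P$. Let $C\subset[-2,0]$ be a nondegenerate compact interval, let $r\ge2$, and let $\delta,\varepsilon,d>0$.*

*Then there is $\bar\gamma\in C^\infty(I)$ such that $\bar\gamma-\gamma$ is supported in the interior of $I$ and $\|\bar\gamma-\gamma\|_{C^r}<\varepsilon$. There are also finitely many disjoint compact intervals $J\subset I$, of total length greater than $|I|-\varepsilon$, each with the following properties.*

(a) *$J$ is a $(C,\delta)$-window of $\bar\gamma$.*

(b) *$\bar\gamma|_J$ is a good curve whose saddle is the continuation of $P$.*

(c) *For $t\in J$ we have $P\notin Z_t$, and some floor lies in the open ball of radius $d$ about $P$.*

*Proof.* By (G3), $\theta$ is irrational at all but countably many points of $I$. Fix such an interior point $t_0$ and use the notation of §4. Steps 1–4 construct arbitrarily short intervals $J$ containing $t_0$. We shrink $I_0$ when necessary, independently of $n$.

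Let $z(c)=\frac12(1+\sqrt{1-4c})$ be the larger fixed point of $q_c$. On $[-3,\frac18]$ we have $0.85<z<2.31$ and $z'<0$. Let $O_n(t,c)$ be the saddle fixed point of $F_n$ near $(z(c),0)$.

**Step 1: a stable arc of $P$ inside the renormalized square.** We claim that, for some $Y_0>0$, $W^s(P)$ contains graphs
$$X=\Sigma_n(Y,t,c),\quad |Y|\le Y_0,\ (t,c)\in\Pi,\qquad\text{with }\Sigma_n\to z(c)\text{ in }C^{r+1}.\tag{3}$$

Choose a small $\rho>0$ such that $(2A+\xi A')/\alpha>1.9$ and $|\xi G_1+yG_2|<1$ for $|\xi|,|y|\le\rho$ and $p$ near $p_0$.

By (G2), $W^s(P)$ contains a short arc $x=h(y)$ with $\alpha h(0)>0$. It therefore contains the arcs $x=\mu^{-k}h(\lambda^ky)$, $|y|\le2$, for large $k$. At $p_0$, the point $f^N(1+\xi,0)$ lies on such an arc when
$$\xi^2A(\xi)=\mu^{-k}h\big(\lambda^k(1+\xi G_1)\big).$$
This equation has solutions of both signs with $|\xi|\asymp\mu^{-k/2}$. They are simple, since the derivative of the left side has order $\mu^{-k/2}$ and that of the right side is $O(\mu^{-k})$.

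Fix a large $k$. We obtain an arc $\Gamma\subset W^s(P)$ crossing the $x$-axis transversally at $(1+\xi_1,0)$, where $\alpha\xi_1>0$ and $|\xi_1|<\rho$. This arc persists for $p$ near $p_0$.

We next show that $W^u(O_n)$ crosses $\Gamma$. Use the coordinates $X$ and $v=y/\lambda^n$ on the long rectangle
$$\Omega_n=\{0.8\le X\le|\alpha|\rho\mu^n,\ |v|\le2\}.$$
By (1), the return map is
$$X'=c+X^2\frac{A(\xi)}\alpha+\alpha(\lambda\mu^2)^n\big(vB(\xi,\lambda^nv)-B(0,\lambda^n)\big),\qquad v'=1+\xi G_1+\lambda^nvG_2 .$$
All images have $0<v'<2$, and in particular $O_n\in\Omega_n$. By (G1), for large $n$ we have $\partial X'/\partial X>1.5$ on $\Omega_n$, while the other three partial derivatives tend uniformly to $0$.

Hence the cone $|dv|\le|dX|$ is invariant, and the $X$-component of a vector in it is multiplied by at least $1.4$. Iterate the right local unstable branch of $O_n$, discarding whatever passes the right side of $\Omega_n$. After finitely many steps we obtain a graph in $W^u(O_n)$, of slope at most $1$, running from $O_n$ to that side.

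In the coordinates $(\xi,y)$, this graph runs from $\xi=O(\mu^{-n})$ to $\xi=\rho\operatorname{sign}\alpha$. Its height is at most $2\lambda^n$ and its slope is at most $|\alpha|(\lambda\mu)^n$. For large $n$ it therefore crosses $\Gamma$ transversally, at a point depending smoothly on $(t,c)\in\Pi$.

For each fixed large $n$, the inclination lemma now gives arcs of $W^s(P)$ that are arbitrarily $C^{r+1}$-close to $W^s_{\rm loc}(O_n)$, jointly over $\Pi$. By (Q3), $W^s_{\rm loc}(O_n)$ converges in $C^{r+1}$ to a segment of $\{X=z(c)\}$. This proves (3).

**Step 2: a slowly varying offset.** By (G2), $W^u(P)$ contains a short arc $y=g(x)$ with $\alpha\beta g(0)>0$, depending smoothly on $p$ near $p_0$. For positive integers $n,j$ put
$$D(t)=\big(\alpha\beta\, g(0)\,\lambda^j\mu^{2n}\big)\big|_{p=(t,0)}>0 .$$
Let $\Delta=\{z(c)^2:c\in C\}\subset[1,4]$ and $\theta_0=\theta(t_0)$. Then
$$\log D(t_0)=\mathrm{const}+(2n-j\theta_0)\log\mu(p_0).$$
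Since $\theta_0$ is irrational, there is a sequence of pairs $(n,j)$ with $n\to\infty$ and $D(t_0)\in\Delta$. From now on we work along this sequence.

We have $j/n\to2/\theta_0$. So $\ell_n=\frac1n\log D$ converges in $C^{r+2}(I_0)$ to
$$\ell=2(1-\theta/\theta_0)\log\mu .$$
Here $\ell(t_0)=0$, and $\ell'(t_0)\ne0$ by (G3). Shrink $I_0$ so that $\ell'$ does not vanish on it. For large $n$ we obtain the following facts.

- The sets $J=D^{-1}(\Delta)$ and $\hat J=D^{-1}([0.9,5])$ are intervals containing $t_0$, with lengths comparable to $1/n$.
- On $\hat J$ we have $D^{(i)}=O(n^i)$ for $i\le r+2$.
- On $\hat J$, the ratio $\max|(\log D)'|/\min|(\log D)'|$ tends to $1$.
- The inverse function $t(u)=\ell_n^{-1}(\frac1n\log u)$ of $D$ is bounded in $C^{r+2}([0.9,5])$.

**Step 3: a fold of $W^u(P)$ inside the renormalized square.** The manifold $W^u(P)$ contains the graph $y=\lambda^jg(\mu^{-j}x)$, $|x|\le2$. Consider its part with $x=1+X/(\alpha\mu^n)$ and $|X|\le1$, at the parameter $p=(t,S_n(t,c))$ with $t\in\hat J$. On this part,
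$$\alpha\mu^{2n}yB(\xi,y)=D(t)\cdot\frac{(\lambda^j\mu^{2n})(p)}{(\lambda^j\mu^{2n})(t,0)}\cdot\frac{\big(\alpha\, g(\mu^{-j}x)B(\xi,y)\big)(p)}{\big(\alpha\beta\, g(0)\big)(t,0)} .$$
Both fractions differ from $1$ by negligible functions, because $j\asymp n$ and the functions $S_n$, $\xi$, $y$, $\mu^{-j}x$ are negligible. The derivatives of $D$ grow only polynomially, so the whole expression equals $D(t)$ plus a negligible function.

The term $\alpha\mu^{2n}\lambda^nB(0,\lambda^n)$ in (1) is negligible by (G1). Formula (2) becomes
$$Y'=(\lambda\mu/\omega)^nXG_1/\alpha+(\lambda/\omega)^n(\mu^{2n}y)G_2 .$$
This is negligible, because $\mu^{2n}y$ has polynomially bounded $C^{r+2}$ norm.

Thus, in the coordinates $\Phi_{n,p}$, the manifold $W^u(P)$ contains an arc
$$X\longmapsto\big(X^2+c+D(t),\;0\big)+\text{negligible},\qquad|X|\le1.\tag{4}$$
It is regularly parametrized, being the image of a graph under a diffeomorphism.

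**Step 4: the new tangency curve.** Use $u=D(t)\in[0.9,5]$ in place of $t$. The signed horizontal distance from the point (4) to the graph (3) converges, in $C^{r+1}$ as a function of $(X,u,c)$, to
$$X^2+c+u-z(c)=X^2+u-z(c)^2 .$$
The critical value $u-z(c)^2$ has positive $c$-derivative. It vanishes exactly at
$$c=\hat c(u):=\sqrt u-u\in(-3,\tfrac18).$$
For large $n$, the two arcs therefore have a quadratic tangency along a graph $c=\hat c_n(u)$, where the splitting function has a simple zero. Moreover $\hat c_n\to\hat c$ in $C^r$. So
$$\gamma_n(t)=S_n\big(t,\hat c_n(D(t))\big),\qquad t\in\hat J,$$
is a tangency curve for $P$. Since $S_n$ is negligible and $D^{(i)}=O(n^i)$, there is $\kappa>0$ with
$$\|\gamma_n\|_{C^r(\hat J)}=O(e^{-\kappa n}).\tag{5}$$
Conditions (G1)–(G3) hold at $p_0$ and are open, so (5) shows that $\gamma_n$ is good for large $n$.

On $J$ put $c(t)=\hat c(D(t))$, $R=N+n$ and $\Phi_t=\Phi_{n,(t,\gamma_n(t))}$. The function $\hat c$ is the inverse of $z^2$, so $c$ maps $J$ onto $C$. On $[1,4]$,
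$$\frac{d\hat c}{d\log u}=\tfrac12\sqrt u-u\in[-3,-\tfrac12].$$
Step 2 then gives $\max|c'|<7\min|c'|$ for large $n$.

At window parameter $c\in C$, the return map is $F_n$ evaluated at the strip parameters $(t(u),\hat c_n(u))$, where $u=z(c)^2$. By Lemma 2(b) and Step 2, it converges to $F^0$ in $C^2(Q\times C)$. Hence $J$ is a $(C,\delta)$-window of $\gamma_n$ for large $n$.

The sets $\Phi_t(Q)$ shrink to a nonperiodic homoclinic point. They therefore miss the orbit of $P$ under the original map, and $P\notin Z_t$. Their images under $f^{N+\lfloor n/2\rfloor}$ shrink to $P$. This gives (c) for large $n$.

**Step 5: gluing.** Fix $0<\tau<1/10$ with $\tau|I|<\varepsilon/2$. Let $J^+$ be the interval concentric with $J$ of length $(1+\tau)|J|$. By Step 2, $J^+\subset\hat J$ for large $n$.

Take a $C^\infty$ function $\chi$ that is supported in the interior of $J^+$, equals $1$ on $J$, and satisfies $\|\chi\|_{C^r}=O(|J|^{-r})=O(n^r)$. By (5), $\|\chi\gamma_n\|_{C^r}<\varepsilon$ for large $n$.

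Now let $t_0$ vary, and keep only those intervals $J^+\subset\operatorname{int}I$ for which all the preceding conclusions hold. Almost every point of $I$ lies in arbitrarily short intervals of this collection. By Vitali's covering theorem, finitely many disjoint ones cover $I$ up to measure less than $\varepsilon/2$.

Let $\bar\gamma-\gamma$ be the sum of the corresponding functions $\chi\gamma_n$. Their supports are disjoint, so $\|\bar\gamma-\gamma\|_{C^r}<\varepsilon$. The corresponding intervals $J$ have total length greater than $|I|-\varepsilon$ and satisfy (a)–(c). ∎

## 7. Proof of Theorem B

**Reduction to good curves.** By (H), Lemma 3 applies near almost every point of $I$. Choose finitely many disjoint compact intervals, each in the interior of an interval $I_0$ given by that lemma, which cover $I$ up to measure less than $\varepsilon/2$.

Using fixed cutoff functions with disjoint supports, we obtain a $C^\infty$ function within $\varepsilon/2$ of $\gamma$ in $C^r$ that is a good curve over each chosen interval. It thus suffices to prove the theorem for a good curve, with $\tilde\gamma-\gamma$ supported in the interior of its interval.

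**Construction of the curve.** Let $\gamma$ be good. Choose $\eta_l>0$ with $|I|\sum_l\eta_l<\varepsilon/2$. For odd $l$, take $(C_l,\delta_l)$ from Lemma 1 with $\eta=\eta_l$. For even $l$, take a pair that produces a sink, as at the end of §3.

Start with $\gamma^0=\gamma$, $K_0=I$ and $d_1=1$. Suppose that $K_{l-1}$ is a finite union of disjoint compact intervals, and that $\gamma^{l-1}$ is good over each of them with saddle $P$. Given any $\varepsilon_l>0$, apply Proposition 4 on each of these intervals. We get a function $\gamma^l$ and a finite union $K_l\subset K_{l-1}$ of disjoint compact intervals with
$$\|\gamma^l-\gamma^{l-1}\|_{C^{r+l}}<\varepsilon_l,\qquad|K_{l-1}\setminus K_l|<\varepsilon_l .$$
The curve $\gamma^l$ is good over each component of $K_l$. For a small enough $d_{l+1}\in(0,d_l)$, it also satisfies:

> $(W_l)$ Each component of $K_l$ is a $(C_l,\delta_l)$-window. For $t\in K_l$, some floor lies in the open ball $B(P,d_l)$, and $\operatorname{dist}(P,Z_t)>d_{l+1}$.

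Condition $(W_l)$ is $C^2$-open. So there is $e_l>0$ such that it holds, with the same window data, for every function within $2e_l$ of $\gamma^l$ in $C^2$. Choose the numbers $\varepsilon_l$ successively so that
$$\sum_l\varepsilon_l<\varepsilon/2\qquad\text{and}\qquad\sum_{i>l}\varepsilon_i<e_l\ \text{ for every }l .$$

Then $\gamma^l$ converges in $C^\infty$ to a function $\tilde\gamma$ with $\|\tilde\gamma-\gamma\|_{C^r}<\varepsilon$. The difference $\tilde\gamma-\gamma$ is supported in the interior of $I$. The limit satisfies $(W_l)$ for every $l$, and $K=\bigcap_lK_l$ has measure greater than $|I|-\varepsilon/2$.

**Selection of parameters.** Apply Lemma 1 to the windows of the limit curve $\tilde\gamma$. At an odd level $l$, it excludes a set of measure less than $\eta_l|I|$. Removing all these sets from $K$ leaves a set of measure greater than $|I|-\varepsilon$. For $t$ in this set, $f_{t,\tilde\gamma(t)}$ has a strange attractor $\Lambda_l$ for every odd $l$ and a sink $\Lambda_l$ for every even $l$.

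These invariant sets are pairwise disjoint. Indeed, let $l<l'$. Every orbit in $\Lambda_{l'}$ visits every floor of level $l'$, so it enters $B(P,d_{l'})\subset B(P,d_{l+1})$. By $(W_l)$, the set $\Lambda_l$ misses this ball. This proves (1).

For (2), take $\sigma_k=\min(e_1,\dots,e_{2k})$. For $|\sigma|<\sigma_k$, the curve $\tilde\gamma+\sigma$ satisfies $(W_1),\dots,(W_{2k})$. Let $G_k$ consist of the pairs $(t,\sigma)$ with $t\in K$ for which the return maps of levels $1,3,\dots,2k-1$ all have an SRB measure as in Lemma 1(a). The preceding argument gives the bound on the slices of $G_k$ and the disjointness of the $k$ attractors.

It remains to check measurability. Invariance and ergodicity are Borel conditions on the pair (parameter, measure). Entropy and Lyapunov exponents are Borel functions of this pair. By the entropy characterization in (Q4), $G_k$ is a finite intersection of projections of Borel sets. So $G_k$ and its slices are analytic sets, and hence Lebesgue measurable. ∎

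## 8. Proof of Theorem A

We apply Theorem B with $t=b$ and $s=a$. The following lemma verifies its hypotheses.

**Lemma 5.** *Let $0<|b_0|<1$, let $a_0\in\mathcal T_{b_0}$, and let $V$ be a neighbourhood of $a_0$. Over some interval around $b_0$ there is an analytic tangency curve $a=\gamma(b)\in V$ that satisfies $|\lambda\mu|<1$ and (H).*

*Proof.* **(i) A homoclinic tangency.** By the inclination lemma, arcs of $W^s(P_1)$ approximate the arc of $W^s(P_2)$ involved in the tangency, jointly with the parameters. The approximating splitting functions are analytic and still take both signs near $a_0$.

After moving $a_0$ slightly, we may therefore assume that the tangency is homoclinic to $P=P_1$ and that its splitting function $m$ changes sign at $a_0$. The saddle $P$ still has a transverse homoclinic point. Pass to an iterate $H^L$ that fixes $P$ with positive eigenvalues. Then $\lambda\mu=|b|^L$.

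**(ii) Nearby tangencies.** Take a small analytic chart in which the local unstable and stable manifolds are the $x$-axis and the $y$-axis. Move the tangency along its orbit to the $y$-axis, where the unstable arc is $x=\varphi(y,p)$.

Pull back $n$ times a stable arc that crosses the $x$-axis at a transverse homoclinic point. This gives stable arcs $x=h_n(y,p)$, with $h_n\to0$ in every $C^r$.

Each iterate in the chart multiplies $x$ by $\mu+O(|x|+|y|)$. The sum of $|x|+|y|$ along an orbit segment in the chart is uniformly bounded. Hence $|h_n|\asymp\mu(p)^{-n}$.

Let $m_n$ be the critical value of $\varphi-h_n$. Both $m$ and $m_n$ are extrema over a fixed interval, so $m-m_n$ lies between the extreme values of $h_n$ on it. On a fixed neighbourhood of $(a_0,b_0)$ we get
$$|m-m_n|\asymp\mu(p)^{-n},\qquad m-m_n\to0\ \text{ in every }C^r.\tag{6}$$

**(iii) A simple zero.** Fix $b=b_0$ and put $\mu_0=\mu(a_0,b_0)$. Let $k$ be the order of the zero of $m$ at $a_0$, so that $|\partial_am|\ge\mathrm{const}\,|m|^{1-1/k}$ nearby. Since $m$ changes sign, $m_n$ has zeros $a_n\to a_0$. For any $\epsilon>0$ and large $n$, (6) gives
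$$|\partial_am(a_n)|\ge\mu_0^{-n(1-1/k+\epsilon)} .$$
On a small fixed interval around $a_0$, interpolation between the $C^0$ bound in (6) and a $C^r$ bound with $r$ large gives
$$|\partial_a(m-m_n)|\le\mu_0^{-n(1-\epsilon)} .$$
Taking $\epsilon<1/(2k)$, we find $\partial_am_n(a_n)\ne0$ for large $n$.

The implicit function theorem now gives an analytic tangency curve $a=\gamma(b)\in V$ near $b_0$. Rename its splitting function $m$, and repeat (ii) for this tangency. The zero sets of the new functions $m_n$ are analytic tangency curves $\gamma_n\to\gamma$ over a common interval. By (6),
$$\tfrac1n\log|\gamma_n(b)-\gamma(b)|\longrightarrow-\log\mu(\gamma(b),b).\tag{7}$$

**(iv) The function $\theta(a,b)$ is not locally constant.** Suppose that it were, and fix $b$. Since $\lambda\mu=|b|^L$, the trace of $DH^L(P)$ would equal a constant $T$ on an interval of values of $a$.

The set of $a\in\mathbb C$ for which $H_{a,b}^L$ has a fixed point in $\mathbb C^2$ with trace $T$ is the projection of an algebraic set. Being infinite, it would be cofinite.

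However, periodic orbits satisfy $x_i^2-a=x_{i+1}+bx_{i-1}$. This gives first $\max|x_i|\le\sqrt{|a|}+2$, and then $|x_i|\sim\sqrt{|a|}$ for all $i$ as $|a|\to\infty$. The trace is therefore $(1+o(1))\prod_{i=1}^L2x_i$, which tends to infinity. This is a contradiction.

**(v) A curve on which $\theta$ varies.** Suppose that $\theta$ equals a constant $\theta_0$ on $\gamma$. Then $\mu=|b|^{-L/(\theta_0-1)}$ on $\gamma$, which is injective in $b$ near $b_0$. By (iv),
$$\theta(\gamma(b)+s,b)-\theta_0=s^{k'}w(s,b),$$
where $k'\ge1$, $w$ is analytic, and $w(0,\cdot)\not\equiv0$. Choose $b_1\ne b_2$ with $w(0,b_i)\ne0$. By (7),
$$\tfrac1n\log|\theta(\gamma_n(b_i),b_i)-\theta_0|\longrightarrow-k'\log\mu(\gamma(b_i),b_i),\qquad i=1,2.$$
The two limits differ, so $\theta$ is nonconstant on $\gamma_n$ for large $n$.

In either case we have an analytic tangency curve on which $\theta$ is nonconstant, and hence irrational outside a countable set. On it $\lambda\mu=|b|^L$ is less than $1$ and has nonzero derivative. ∎

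**Proof of Theorem A(3).** Apply Theorem B to a short piece of the curve from Lemma 5. Part (1) gives the arc. Part (2) and Fubini's theorem give the set of positive area.

**Proof of Theorem A(2).** It suffices to treat the countably many intervals $V$ with rational endpoints. By Lemma 5, the set $\{b:\mathcal T_b\cap V\ne\emptyset\}$ is covered by countably many intervals $I$, each carrying a tangency curve with values in $V$ to which Theorem B applies.

Fix such an $I$. For every small $\varepsilon$, Theorem B(1) gives the first assertion for all $b\in I$ outside a set of measure less than $\varepsilon$. The assertion thus holds for almost every $b\in I$.

For the second assertion, shrink $\sigma_k$ so that the translated curves stay in $V$. By Fubini's theorem, the set of $b\in I$ for which $\{\sigma:(b,\sigma)\in G_k\}$ is null has measure at most $\varepsilon$. Let $\varepsilon\to0$ and take the union of the exceptional sets over $k$.

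**Proof of Theorem A(1).** We use three known results.

- Arai and Ishii [AI, Main Theorem and §5] prove that there is a function $a_{\rm tgc}(b)$ such that $H_{a,b}$ is a hyperbolic horseshoe exactly for $a>a_{\rm tgc}(b)$, and has entropy $\log2$ exactly for $a\ge a_{\rm tgc}(b)$. Near this value they identify an unstable arc and a stable arc of fixed saddles. These arcs meet in two points for $a>a_{\rm tgc}(b)$, are tangent for $a=a_{\rm tgc}(b)$, and are disjoint for $a<a_{\rm tgc}(b)$.
- For a real Hénon map of entropy $\log2$, such a tangency is quadratic [BS].
- The complex stable and unstable manifolds of any two saddles, equal or not, have nonperiodic transverse intersections. When the real map has entropy $\log2$, all these intersections are real [BLS, §§9–10].

The first two results give a quadratic tangency whose splitting function changes sign. The third gives the required transverse intersections. Hence $a_{\rm tgc}(b)\in\mathcal T_b$. ∎

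The proof in [AI] is computer-assisted, and we use it only in this last step. It is not needed for small $|b|$. In the coordinates $(x,\sqrt{|b|}\,y)$ the Hénon family is then close to $F^0$, and the argument of Lemma 3 gives a point of $\mathcal T_b$ near $a=-c_*$.
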